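\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dimH}{\operatorname{dim}_{\mathcal H}}
\newcommand{\sq}{\operatorname{sq}}
\newcommand{\T}{\mathbb T}
\newcommand{\cQ}{\mathcal Q}

\title{Counterexamples to the Rudnick--Sarnak--Zaharescu conjecture on the correlations of $n^2\alpha$ modulo one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the correlations, at the scale of the mean spacing, of the sequences
\[
x_n = n^d\alpha \pmod 1, \qquad d\geq 2.
\]
Rudnick, Sarnak and Zaharescu conjectured in 2001 that for $d=2$ all correlations are Poissonian if $\alpha$ is of type $2+\epsilon$ for every $\epsilon>0$ and the denominators of its convergents are nearly square-free. We disprove this conjecture. At each level $m\geq 4$ it fails on a set of Hausdorff dimension at least $1-1/m$, so the counterexamples have full dimension. It also fails for some numbers with bounded partial quotients. When $d\geq 3$, the failure starts already at the triple correlation. The proofs use Diophantine sets whose denominators are restricted to perfect powers, together with the Duffin--Schaeffer overlap estimate and a transference argument that lets us remove from them a set of larger dimension.
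\end{abstract}

\maketitle

\section{Introduction}

The fractional parts of a polynomial are expected to be spaced like independent random points, unless the arithmetic of its coefficients prevents it. The model case is
\begin{equation}\label{eq:Sequence}
x_n = n^d\alpha \in \T=\mathbb R/\mathbb Z, \qquad n \in \mathbb N,
\end{equation}
with $d\geq2$ and $\alpha$ fixed. For $d=2$, Rudnick, Sarnak and Zaharescu \cite{RSZ} identified two obstructions to randomness, both visible in the continued fraction of $\alpha$, and conjectured that there are no others. In this article we show that the conjecture is false:
\begin{itemize}
\item It fails at every level $m\geq 4$, and the counterexamples form a set of Hausdorff dimension $1$ (Theorem~\ref{thm:Main}).
\item It fails even if $\alpha$ is also required to have bounded partial quotients (Theorem~\ref{thm:Bounded}).
\item It cannot be repaired by imposing any other condition of Borel--Cantelli type on the convergents, and the same is true in every degree (Theorem~\ref{thm:General}).
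\end{itemize}
Our approach comes from the work of Banica, Eceizabarrena, Nahmod and Vega \cite{BENV} on generalized Riemann functions. They single out the rationals where the local behavior is extreme, encode them in a Diophantine set with restricted denominators, remove a second Diophantine set to control all other approximations, and compute the dimension of what is left. We follow this scheme with perfect powers as denominators. The new difficulty is that the set we remove has larger dimension than the set we remove it from. Section~\ref{sec:Overview} explains how we deal with this.

\subsection{Correlations and arithmetic obstructions}

The first $N$ terms of \eqref{eq:Sequence} have mean spacing $1/N$. The $m$-level correlation counts the $m$-tuples of terms that lie within a bounded multiple of this distance, and it is called Poissonian if the count agrees in the limit with that of independent uniform points. When $d=2$ these statistics are tied to the energy levels of the boxed oscillator, one of the integrable systems considered by Berry and Tabor \cite{BT}; see \cite{RS}.

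The first obstruction for $n^2\alpha$ is the existence of very good rational approximations $a/q$, which force the points close to the grid $\mathbb Z/q$. The second, found in \cite{RSZ}, is that a large square factor of $q$ makes many of the numbers $an^2/q$ coincide modulo one. The conjecture rules out both by conditions on the convergents of $\alpha$. However, the second obstruction is already active for fractions that are too far from $\alpha$ to be convergents. All our results exploit this.

\subsection{Definitions and notation}

We write $\|x\|$ for the distance from $x$ to the nearest integer, $|E|$ for the Lebesgue measure, $\dimH$ for the Hausdorff dimension and $\varphi$ for Euler's totient function. The notation $A\lesssim B$ means $A\leq CB$, where $C$ may depend on the fixed parameters.

\subsubsection{Correlations}
For $m\geq2$ and $f\in C_c(\mathbb R^{m-1})$, let
\[
R_m(N,f)=\frac1N\sum_{\substack{n_1,\dots,n_m\leq N\\ \text{distinct}}}\ \sum_{k_2,\dots,k_m\in\mathbb Z}
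f\big(N(x_{n_2}-x_{n_1}+k_2),\dots,N(x_{n_m}-x_{n_1}+k_m)\big).
\]
The sequence is \textbf{Poissonian at level $m$} if $R_m(N,f)\to\int f$ for all such $f$, and it is \textbf{Poissonian} if this holds for every $m\geq 2$. For $\lambda>0$, let
\[
C_m(N,\lambda)=\frac1N\,\#\big\{\text{distinct } n_1,\dots,n_m\leq N : x_{n_1},\dots,x_{n_m}\text{ lie in an arc of length }\lambda/N\big\},
\]
where the tuples are ordered. The set of $y\in\mathbb R^{m-1}$ with $\operatorname{diam}\{0,y_2,\dots,y_m\}\leq\lambda$ has volume $m\lambda^{m-1}$. Approximating its indicator by continuous functions of the diameter,\footnote{These test functions are symmetric in the $m$ points, as is required in \cite{RSZ}.} we see that a sequence that is Poissonian at level $m$ satisfies
\begin{equation}\label{eq:Poisson}
\lim_{N\to\infty}C_m(N,\lambda)=m\lambda^{m-1},\qquad \forall \lambda>0.
\end{equation}
We say that the $m$-level correlation is \textbf{unbounded} if $\limsup_{N\to\infty} C_m(N,\lambda)=\infty$ for all $\lambda>0$.

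\subsubsection{Conditions on the convergents}
An irrational $\alpha$ is of type $\kappa$ if $|\alpha-a/q|\geq c\,q^{-\kappa}$ for some $c>0$ and all fractions $a/q$. Let $\sq(r)$ be the largest $s\in\mathbb N$ such that $s^2\mid r$, and let $\widetilde r=r/\sq(r)^2$ be the square-free part of $r$. Denoting the convergents of $\alpha$ by $p_n/q_n$, we define
\[
\mathcal D=\Big\{\alpha\notin\mathbb Q \,:\, \alpha\text{ is of type }2+\epsilon\text{ for all }\epsilon>0,\ \text{ and }\ \lim_{n\to\infty}\frac{\log\widetilde q_n}{\log q_n}=1\Big\}.
\]

\subsubsection{Diophantine sets}
For $\psi:\mathbb N\to[0,\infty)$, $\cQ\subset\mathbb N$ and $\mu>1$, let
\begin{align*}
A_\psi&=\Big\{\alpha\in\T : \Big|\alpha-\frac pr\Big|<\psi(r)\text{ for infinitely many reduced fractions }\frac pr\Big\},\\
A_{\mu,\cQ}&=\Big\{\alpha\in\T : \Big|\alpha-\frac aq\Big|\leq\frac{2}{q^\mu}\text{ for infinitely many reduced fractions }\frac aq\text{ with }q\in\cQ\Big\}.
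\end{align*}
The exponent of convergence of $\cQ$ is $\nu(\cQ)=\inf\{\gamma\geq0:\sum_{q\in\cQ}q^{-\gamma}<\infty\}$.

\subsection{Results}

Rudnick and Sarnak \cite{RS} proved that \eqref{eq:Sequence} is Poissonian at level $2$ for almost every $\alpha$. For $d=2$, it was shown in \cite{RSZ} that for every $\kappa>23/8$ there is an $\alpha$ of type $\kappa$ whose $5$-level correlation diverges along a subsequence. The convergents of those examples have large square factors, and the following was proposed.

\begin{conj}[Rudnick--Sarnak--Zaharescu \cite{RSZ}]
If $\alpha\in\mathcal D$, then $n^2\alpha$ modulo one is Poissonian.
\end{conj}

Our first result disproves it.

\begin{thm}\label{thm:Main}
Let $m\geq4$. Then
\[
\dimH\big\{\alpha\in\mathcal D : n^2\alpha\text{ is not Poissonian at level }m\big\}\geq1-\frac1m.
\]
If $m\geq5$, the same bound holds for the set of $\alpha\in\mathcal D$ whose $m$-level correlation is unbounded. In particular, the counterexamples to the conjecture form a set of Hausdorff dimension $1$.
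\end{thm}

Replacing the condition on the type by the strongest possible one does not help.

\begin{thm}\label{thm:Bounded}
There exists $\alpha\in\mathcal D$ with bounded partial quotients such that the $m$-level correlation of $n^2\alpha$ is unbounded for every $m\geq5$.
\end{thm}

\begin{rem}\hfill
\begin{enumerate}[(a)]
\item By Proposition~\ref{thm:Clusters} below, if $n^2\alpha$ is Poissonian, then for every $\epsilon>0$ we have $\|v^2\alpha\|\geq v^{-1-\epsilon}$ for all large $v$. This holds for almost every $\alpha$, and the hypotheses of a corrected conjecture have to imply it.
\item The failure is caused by clusters of $O(N^{1/4})$ points. They are too small to affect the levels $m=2,3$ or the distribution of the gaps, so we do not settle the conjectures on those statistics. Neither do we decide whether $n^2\alpha$ is Poissonian for almost every $\alpha$.
\item We do not know if the bound $1-1/m$ is sharp for a fixed $m$.
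\end{enumerate}
\end{rem}

Theorem~\ref{thm:Main} is a particular case of the following.

\begin{thm}\label{thm:General}
Let $d\geq2$ and $m\geq 2d/(d-1)$. Let $\psi$ satisfy
\begin{equation}\label{eq:Psi}
0\leq\psi(r)\leq\frac1{r^2}\quad\text{for all } r\in \mathbb N,\qquad\qquad\sum_{r=1}^\infty r\,\psi(r)<\infty.
\end{equation}
Then
\[
\dimH\big\{\alpha\notin A_\psi : n^d\alpha\text{ is not Poissonian at level }m\big\}\geq1-\frac1m.
\]
If $m>2d/(d-1)$, the same bound holds for the set of $\alpha\notin A_\psi$ whose $m$-level correlation is unbounded.
\end{thm}

\begin{rem}\label{rem:General}\hfill
\begin{enumerate}[(a)]
\item For $d\geq3$ the theorem applies to all $m\geq3$.
\item Let $\mathcal B\subset\mathbb N$ and $\Phi\geq1$ be such that $\sum_{r\in\mathcal B}1/r<\infty$ and $\sum_r 1/(r\Phi(r))<\infty$. Put $\psi(r)=r^{-2}$ on $\mathcal B$ and $\psi(r)=r^{-2}/\Phi(r)$ elsewhere, so that \eqref{eq:Psi} holds. If $a_n$ are the partial quotients, then $|\alpha-p_n/q_n|<1/(a_{n+1}q_n^2)$. Hence every irrational $\alpha\notin A_\psi$ satisfies
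\[
q_n\notin\mathcal B\quad\text{ and }\quad a_{n+1}\leq\Phi(q_n),\qquad\text{for all large }n.
\]
Thus no condition of this form implies that $n^d\alpha$ is Poissonian.
\end{enumerate}
\end{rem}

Behind Theorem~\ref{thm:General} there is an exact dimension formula.

\begin{thm}\label{thm:Dimension}
Let $\cQ\subset\mathbb N$ be infinite with $\inf_{q\in\cQ}\varphi(q)/q>0$, and let $\mu>1+\nu(\cQ)$. Let $\psi\geq0$ satisfy $\sum_r r\psi(r)<\infty$ and $\psi(q)\leq q^{-\mu}$ for all $q\in\cQ$. Then
\[
\dimH\big(A_{\mu,\cQ}\setminus A_\psi\big)=\frac{1+\nu(\cQ)}{\mu}.
\]
\end{thm}

\subsection{Related literature}

For $d=2$, other proofs of the theorem of Rudnick and Sarnak were given by Marklof and Str\"ombergsson \cite{MS} and by Heath-Brown \cite{HB}. Aistleitner, Larcher and Lewko \cite{ALL} showed that the exceptional set at level $2$ has Hausdorff dimension less than $1$. For higher levels, \cite{RSZ} and Zaharescu \cite{Z} obtained Poissonian behavior along subsequences for certain well approximable $\alpha$, and Technau and Walker \cite{TW} studied the triple correlation for almost every $\alpha$ at longer scales. The clustering caused by square factors is due to \cite{RSZ}. We are not aware of an earlier counterexample to the conjecture.

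On the Diophantine side, the dimension of $A_{\mu,\cQ}$ itself goes back to Borosh and Fraenkel \cite{BF}. Differences of limsup sets appear in the study of exact approximation orders, see Bugeaud \cite{Bu}, and with restricted denominators in \cite{BENV}. Theorem~\ref{thm:Bounded} uses the folding lemma for continued fractions of Mend\`es France \cite{MF} and Shallit \cite{Sh}.

\subsection{Structure of the article}

Section~\ref{sec:Overview} describes the strategy and proves the two measure theoretic tools we need. In Section~\ref{sec:Preliminary} we express both the failure of \eqref{eq:Poisson} and the hypotheses of the conjecture in terms of Diophantine sets. Theorems~\ref{thm:Dimension}, \ref{thm:General} and \ref{thm:Main} are proved in Section~\ref{sec:Dimension}, and Theorem~\ref{thm:Bounded} in Section~\ref{sec:Bounded}.

\section{An overview of the argument and of the Diophantine tools}\label{sec:Overview}

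\subsection{General argument}

Let $d=2$, and suppose that $\alpha=a/q+\theta$ with $q=v^2$ and $|\theta|\approx q^{-\mu}$. If $v\mid n$, then $n^2\alpha\equiv n^2\theta \pmod 1$. For $N\approx q^{\mu/3}$, the terms $x_n$ with $n\leq N$ and $v\mid n$ therefore lie within $O(1/N)$ of the origin. There are about $N^{1-3/(2\mu)}$ of them, which makes the high correlations unbounded as soon as $\mu>3/2$. On the other hand, $a/q$ is not a convergent if $|\theta|\geq q^{-2}$. This leaves the range $3/2<\mu\leq2$, in which the conjecture imposes no condition on $q$.

We must then find numbers in $A_{\mu,\cQ}$, with $\cQ$ a set of squares, whose actual convergents are well behaved. This means removing a set $A_\psi$. In \cite{BENV} such a removal is justified by showing that the removed set is negligible for the relevant Hausdorff measure. Here that is impossible, since $\dimH A_{\mu,\cQ}<1$ while the numbers that fail to be of type $2+\epsilon$ for some $\epsilon$ already form a set of dimension $1$. We show instead that the two sets are nearly independent.

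\subsection{Lebesgue measure: the Duffin--Schaeffer overlap estimate}

The independence comes from a counting argument of Duffin and Schaeffer \cite{DS}.

\begin{lem}\label{thm:Overlap}
Let $q,r\in\mathbb N$ and $\delta>0$. There are at most $2qr\delta$ pairs $(a \bmod q,\ p\bmod r)$ such that $0<\|a/q-p/r\|\leq\delta$.
\end{lem}

\begin{proof}
Let $g=\gcd(q,r)$ and $L=qr/g$. The map $(a,p)\mapsto a/q-p/r$ is a homomorphism onto $L^{-1}\mathbb Z/\mathbb Z$, so each of its fibers has $g$ elements. At most $2L\delta$ nonzero elements of $L^{-1}\mathbb Z/\mathbb Z$ have norm at most $\delta$.
\end{proof}

\subsection{Hausdorff dimension: transference inside a compact set}

The Mass Transference Principle of Beresnevich and Velani \cite{BV} computes the dimension of a limsup set, but it does not locate that set with respect to a given nowhere dense set. We use the following substitute, which adapts an energy criterion of Persson and Reeve \cite{PR}. By a step function we mean a finite linear combination of indicators of arcs.

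\begin{prop}\label{thm:Transference}
Let $0<\sigma<1$ and let $G\subset\T$ be compact with $|G|>0$. For $j\in\mathbb N$, let $F_j\geq0$ be a step function that vanishes outside a compact set $S_j$. Assume that
\begin{enumerate}[(i)]
\item $\int_{G\cap J}F_j\to|G\cap J|$ as $j\to\infty$, for every arc $J$;
\item $\iint_{\|x-y\|\leq h}F_j(x)F_j(y)\,dx\,dy\lesssim h^\sigma$, uniformly in $j$ and in $0<h\leq1$.
\end{enumerate}
Then $\dimH\big(G\cap\limsup_j S_j\big)\geq\sigma$.
\end{prop}

\begin{proof}
Fix $0<\gamma<\sigma$ and write $I(g)=\iint\|x-y\|^{-\gamma}g(x)g(y)\,dx\,dy$. Let $g$ be the product of $\mathbf 1_G$ and a nonnegative step function. Then $gF_j$ has the same form, and we claim that
\begin{equation}\label{eq:OneStep}
\lim_{j\to\infty}\int gF_j=\int g,\qquad\qquad\limsup_{j\to\infty}I(gF_j)\leq I(g).
\end{equation}
By (i), $\int_JgF_j\to\int_Jg$ for every arc $J$. This gives the first limit, and also the weak convergence of $(gF_j)\otimes(gF_j)$ to $g\otimes g$ as measures on $\T^2$. For $0<\eta<1$, bound
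\[
\|x-y\|^{-\gamma}\leq\min\big(\|x-y\|^{-\gamma},\eta^{-\gamma}\big)+\|x-y\|^{-\gamma}\,\mathbf 1_{\|x-y\|\leq\eta}.
\]
The first term is continuous, so its contribution to $I(gF_j)$ has a limit, which is at most $I(g)$. By (ii), the contribution of the second is
\[
\lesssim\|g\|_\infty^2\sum_{i\geq0}(2^{-i}\eta)^{\sigma-\gamma}\lesssim\|g\|_\infty^2\,\eta^{\sigma-\gamma},
\]
uniformly in $j$. Letting $\eta\to0$ proves \eqref{eq:OneStep}.

Let $g_0=\mathbf 1_G$. By \eqref{eq:OneStep} we can choose inductively $j_1<j_2<\cdots$ so that the functions $g_k=g_{k-1}F_{j_k}$ satisfy
\[
\frac{|G|}2<\int g_k<2,\qquad\qquad I(g_k)<I(g_0)+1<\infty.
\]
Let $\omega$ be a weak limit point of the measures $g_k\,dx$. It is nonzero, and it is supported on the compact set $G\cap\bigcap_kS_{j_k}$. Passing to the limit with the truncated kernel and then using monotone convergence, we get $\iint\|x-y\|^{-\gamma}\,d\omega\,d\omega\leq I(g_0)+1$. A set that carries a nonzero measure of finite $\gamma$-energy has dimension at least $\gamma$ \cite[Section 4.3]{F}. We conclude by letting $\gamma\to\sigma$.
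\end{proof}

\section{Preliminary results on clusters and convergents}\label{sec:Preliminary}

\subsection{Correlations near fractions whose denominator is a power}

We first make the computation of Section~\ref{sec:Overview} precise. Keeping track of $\lambda$ allows us to treat the critical level.

\begin{prop}\label{thm:Clusters}
Let $d,m\geq2$, $\mu>1+1/d$ and $\sigma=(d+1)/(d\mu)$. Suppose that for infinitely many $v\in\mathbb N$ there is $a\in\mathbb Z$ such that $|\alpha-a/v^d|\leq2v^{-d\mu}$.
\begin{enumerate}[(a)]
\item If $\sigma<1-1/m$, the $m$-level correlation of $n^d\alpha$ is unbounded.
\item If $\sigma=1-1/m$, the sequence $n^d\alpha$ is not Poissonian at level $m$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\lambda>0$. For each such $v$, put $\theta=\alpha-a/v^d$ and
\[
N=\Big\lfloor\big(\lambda v^{d\mu}/2\big)^{1/(d+1)}\Big\rfloor,\qquad M=\lfloor N/v\rfloor.
\]
If $n\leq N$ is a multiple of $v$, then $n^d\alpha\equiv n^d\theta\pmod1$. These numbers $n^d\theta$ have the same sign, and
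\[
|n^d\theta|\leq2N^dv^{-d\mu}\leq\lambda/N.
\]
Hence $M$ of the first $N$ terms lie in an arc of length $\lambda/N$. As $v\to\infty$ we have $N\sim(\lambda/2)^{1/(d+1)}v^{1/\sigma}$, and therefore $M\sim(\lambda/2)^{\sigma/(d+1)}N^{1-\sigma}\to\infty$. Thus
\[
C_m(N,\lambda)\geq\frac{M(M-1)\cdots(M-m+1)}N=(1+o(1))\Big(\frac\lambda2\Big)^{\frac{m\sigma}{d+1}}N^{m(1-\sigma)-1}.
\]
This proves (a). If $\sigma=1-1/m$, we get
\[
\limsup_{N\to\infty}C_m(N,\lambda)\geq(\lambda/2)^{(m-1)/(d+1)}.
\]
For small $\lambda$ this exceeds $m\lambda^{m-1}$, so \eqref{eq:Poisson} fails.
\end{proof}

\subsection{The hypotheses of the conjecture as a limsup condition}

\begin{lem}\label{thm:Psi0}
There exists $\psi_0$ satisfying \eqref{eq:Psi} such that every irrational $\alpha\notin A_{\psi_0}$ belongs to $\mathcal D$.
\end{lem}

\begin{proof}
Let $\Phi(r)=(\log3r)^2$ and $\mathcal B=\{r:\sq(r)>\Phi(r)\}$. For $X\geq1$,
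\[
\#\big(\mathcal B\cap[X,2X)\big)\leq\sum_{s>\Phi(X)}\frac{2X}{s^2}\lesssim\frac X{\Phi(X)}.
\]
Summing over dyadic $X$ gives $\sum_{r\in\mathcal B}1/r<\infty$. Let $\psi_0$ be the function associated with $\mathcal B$ and $\Phi$ in Remark~\ref{rem:General}(b), and let $\alpha\notin A_{\psi_0}$ be irrational. All but finitely many reduced fractions satisfy $|\alpha-p/r|\geq r^{-2}/\Phi(r)$, so $\alpha$ is of type $2+\epsilon$ for every $\epsilon>0$. Moreover, for large $n$ we have $q_n\notin\mathcal B$, and hence $\widetilde q_n\geq q_n/(\log3q_n)^4$.
\end{proof}

\section{Proof of Theorems~\ref{thm:Main}, \ref{thm:General} and \ref{thm:Dimension}: Dimension of the counterexamples}\label{sec:Dimension}

Let $\cQ$, $\mu$ and $\psi$ be as in Theorem~\ref{thm:Dimension}, and write $\nu=\nu(\cQ)$ and $\rho_q=q^{-\mu}$. Since $\mu>1$, after discarding finitely many elements of $\cQ$ we may assume that $3\rho_q\leq1/q$ for all $q\in\cQ$. Define
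\[
E_q=\bigcup_{\substack{a\bmod q\\(a,q)=1}}\Big[\frac aq+\rho_q,\ \frac aq+2\rho_q\Big],\qquad\qquad f_q=\frac{\mathbf 1_{E_q}}{\varphi(q)\rho_q}.
\]
The intervals are disjoint, so $\int f_q=1$. They are shifted away from $a/q$ so that this fraction does not approximate their points too well. The sets to be avoided are the open sets
\[
U_r=\bigcup_{\substack{p\bmod r\\(p,r)=1}}\Big(\frac pr-\psi(r),\ \frac pr+\psi(r)\Big).
\]
Since $|U_r|\leq2r\psi(r)$, we can fix $R_0$ such that the compact set
\[
G=\T\setminus\bigcup_{r\geq R_0}U_r
\]
has positive measure. Observe that $G\cap A_\psi=\emptyset$. We now check the two hypotheses of Proposition~\ref{thm:Transference}.

\subsection{Equidistribution inside $G$}

\begin{lem}\label{thm:Equidistribution}
For every arc $J$, we have $\int_{G\cap J}f_q\to|G\cap J|$ as $q\to\infty$ in $\cQ$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:Independence}
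\int_{U_r}f_q\lesssim r\psi(r),\qquad\text{uniformly in }q\in\cQ\text{ and }r\in\mathbb N.
\end{equation}
If $r=q$ the integral vanishes, because the points of $E_q$ are at distance at least $\rho_q\geq\psi(q)$ from $\mathbb Z/q$. Let $r\neq q$ and $\delta=\psi(r)$. Reduced fractions $a/q$ and $p/r$ are then distinct in $\T$. Their intervals meet only if $\|a/q-p/r\|\leq2\rho_q+\delta$, and the intersection has measure at most $\min(\rho_q,2\delta)$. By Lemma~\ref{thm:Overlap},
\[
|E_q\cap U_r|\leq2qr\,(2\rho_q+\delta)\min(\rho_q,2\delta)\leq10\,qr\rho_q\delta.
\]
Dividing by $\varphi(q)\rho_q\gtrsim q\rho_q$ gives \eqref{eq:Independence}.

By M\"obius inversion, an arc $J'$ contains $|J'|\varphi(q)+O(\tau(q))$ reduced fractions with denominator $q$, where $\tau$ is the divisor function. Since $\tau(q)/\varphi(q)\to0$ and $\rho_q\to0$, it follows that $\int_{J'}f_q\to|J'|$. For $R>R_0$, the set $G_R=\T\setminus\bigcup_{R_0\leq r\leq R}U_r$ is a finite union of arcs, so $\int_{G_R\cap J}f_q\to|G_R\cap J|$. As $G\subset G_R$ and $G_R\setminus G\subset\bigcup_{r>R}U_r$, we deduce from \eqref{eq:Independence} that
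\[
\limsup_{q\to\infty}\Big|\int_{G\cap J}f_q-|G\cap J|\Big|\lesssim\sum_{r>R}r\psi(r).
\]
The right-hand side tends to zero as $R\to\infty$.
\end{proof}

\subsection{Non-concentration}

For dyadic $X$, let $\cQ_X=\cQ\cap[X,2X)$ and $n_X=\#\cQ_X$. When $n_X\geq1$, define
\[
F_X=\frac1{n_X}\sum_{q\in\cQ_X}f_q,\qquad\qquad S_X=\bigcup_{q\in\cQ_X}E_q.
\]

\begin{lem}\label{thm:NonConcentration}
For $0<\sigma<1$ and $0<h\leq1$,
\[
\iint_{\|x-y\|\leq h}F_X(x)F_X(y)\,dx\,dy\lesssim h+h^\sigma\,\frac{X^{\mu\sigma-1}}{n_X}.
\]
\end{lem}

\begin{proof}
Let $\rho=X^{-\mu}$. The function $F_X$ is a convex combination of the uniform probability densities on at most $2Xn_X$ intervals, one for each reduced fraction with denominator in $\cQ_X$. The lengths are comparable to $\rho$, and the weights are $\lesssim1/(Xn_X)$. For two such intervals, the probability that $\|x-y\|\leq h$ is $\lesssim\min(1,h/\rho)$, and it vanishes unless the two fractions are within $h+2\rho$ of each other. By Lemma~\ref{thm:Overlap}, this happens for at most $8X^2n_X^2(h+2\rho)$ pairs of distinct fractions. Adding the diagonal pairs, the integral is
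\[
\lesssim\frac{\min(1,h/\rho)}{(Xn_X)^2}\Big(X^2n_X^2(h+\rho)+Xn_X\Big)\lesssim h+\frac{\min(1,h/\rho)}{Xn_X}.
\]
It remains to use $\min(1,h/\rho)\leq(h/\rho)^\sigma$.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:Dimension}]
If $\sigma>(1+\nu)/\mu$, then $\sum_{q\in\cQ}q\cdot q^{-\mu\sigma}<\infty$. Covering $A_{\mu,\cQ}$ by the intervals that define it, we get $\dimH A_{\mu,\cQ}\leq\sigma$. This proves the upper bound.

Let now $0<\sigma<(1+\nu)/\mu$. Since $\mu\sigma-1<\nu$ and $\cQ$ is infinite, there are infinitely many dyadic $X$ such that $n_X\geq\max(1,X^{\mu\sigma-1})$. Along them, Lemmas~\ref{thm:Equidistribution} and \ref{thm:NonConcentration} show that the functions $F_X$ satisfy (i) and (ii) in Proposition~\ref{thm:Transference}. Since
\[
G\cap\limsup_X S_X\subset A_{\mu,\cQ}\setminus A_\psi,
\]
the latter set has dimension at least $\sigma$. We conclude by letting $\sigma\to(1+\nu)/\mu$.
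\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:General}]
Let $\cQ=\{v^d: v\text{ prime}\}$. Then $\varphi(q)\geq q/2$ on $\cQ$, and $\nu(\cQ)=1/d$ because $\sum_{v \text{ prime}}1/v=\infty$. Given $\sigma$ with $\frac{d+1}{2d}\leq\sigma<1$, let $\mu=(d+1)/(d\sigma)$. Then $1+1/d<\mu\leq2$, so $\psi(q)\leq q^{-2}\leq q^{-\mu}$. By Theorem~\ref{thm:Dimension},
\[
\dimH\big(A_{\mu,\cQ}\setminus A_\psi\big)=\sigma,
\]
and Proposition~\ref{thm:Clusters} applies to every point of this set.

The condition $m\geq2d/(d-1)$ is equivalent to $1-\frac1m\geq\frac{d+1}{2d}$. We may thus take $\sigma=1-1/m$, and Proposition~\ref{thm:Clusters}(b) gives the first statement. If $m>2d/(d-1)$, we may take any $\sigma<1-1/m$ close enough to $1-1/m$, and Proposition~\ref{thm:Clusters}(a) gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
Apply Theorem~\ref{thm:General} with $d=2$ and the function $\psi_0$ of Lemma~\ref{thm:Psi0}. Discarding the rationals does not change the dimension. The last statement follows by letting $m\to\infty$.
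\end{proof}

\section{Proof of Theorem~\ref{thm:Bounded}: Counterexamples with bounded partial quotients}\label{sec:Bounded}

The numbers with bounded partial quotients form a null set, so the previous argument does not apply. We instead prove the following by a random construction.

\begin{prop}\label{thm:BoundedApproximation}
Let $3/2<\mu<2$. There exists $\alpha\in\mathcal D$ with bounded partial quotients such that, for infinitely many $v$, there is $b\in\mathbb Z$ with $|\alpha-b/v^2|\leq v^{-2\mu}$.
\end{prop}

Theorem~\ref{thm:Bounded} follows by choosing $\mu>15/8$. Indeed, then $\sigma=3/(2\mu)<4/5$, and Proposition~\ref{thm:Clusters}(a) applies to every $m\geq5$.

\subsection{Continuants and folding}

For a word $w=(a_1,\dots,a_n)$ of positive integers, let $\overline w$ be its reversal, let $[w]=[0;a_1,\dots,a_n]$, and let $K(w)$ be the denominator of $[w]$. We write concatenation as a product, and the empty word has $K=1$. The matrix
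\[
M(w)=\begin{pmatrix}a_1&1\\1&0\end{pmatrix}\cdots\begin{pmatrix}a_n&1\\1&0\end{pmatrix}
\]
has determinant $\pm1$, its first column consists of the denominator and the numerator of $[w]$, and $M(\overline w)=M(w)^T$. We also use these standard facts (see \cite{Kh}):
\begin{itemize}
\item $K(\overline w)=K(w)$ and $K(w)K(w')\leq K(ww')\leq2K(w)K(w')$.
\item Every rational equals $[w]$ for at most two words $w$.
\item Two continued fractions that begin with $w$ differ by at most $K(w)^{-2}$.
\end{itemize}

The folding lemma \cite{MF,Sh} produces square denominators without large partial quotients. We need only one case of it.

\begin{lem}\label{thm:Folding}
Let $u$ be a word and write $[u\,(2)]=a/v$ in lowest terms. Then
\[
[u\,(3,1)\,\overline u]=\frac{av\pm1}{v^2},\qquad\qquad K\big(u\,(3,1)\,\overline u\big)=v^2.
\]
\end{lem}

\begin{proof}
Let $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We have $M(3,1)=\left(\begin{smallmatrix}4&3\\1&1\end{smallmatrix}\right)=\binom21\binom21^T+J$, and also $M(u)\binom21=\binom va$ and $M(u)JM(u)^T=\pm J$. Hence $M(u\,(3,1)\,\overline u)=\binom va\binom va^T\pm J$, and it suffices to read the first column.
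\end{proof}

\begin{lem}\label{thm:TwoWords}
Let $w$ be a word and $s\in\mathbb N$. At most two nonempty words $z$ with $K(z)<s$ satisfy $s^2\mid K(wz)$. The same holds with $K(zw)$ in place of $K(wz)$.
\end{lem}

\begin{proof}
We have $K(wz)=\zeta\cdot\xi$, where $\zeta$ is the first row of $M(w)$ and $\xi$ is the first column of $M(z)$. Since $\zeta$ is primitive, the lattice $\{\xi\in\mathbb Z^2:s^2\mid\zeta\cdot\xi\}$ has index $s^2$, so the determinant of any two of its vectors is a multiple of $s^2$. If both vectors have entries in $(0,s)$, this determinant must vanish. If they are also primitive, they are equal. Thus $[z]$ is uniquely determined. The second statement follows by reversing the words.
\end{proof}

\subsection{The construction}

Fix $D\in\mathbb N$ such that $2D+1>\mu(D+1)$, and then an integer $B$ that is large in terms of $D$ and $\mu$. A \textbf{block} is a word $z$ whose last digit is at least $2$ and such that $B<K(z)\leq2B$. The number of blocks is
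\begin{equation}\label{eq:Blocks}
\beta=\sum_{B<r\leq2B}\varphi(r)\geq\frac{B^2}2\geq(8B)^{3/2}.
\end{equation}
The digits of a block are at most $2B$. A proper prefix $z'$ of a block $z$ has $K(z')\leq K(z)/2\leq B$, so it is not a block. Consequently, a concatenation of blocks can be decomposed in only one way, reading from the left.

Let $k_j=j!$. Let $x_j$ be a concatenation of $k_j$ blocks and $y_j$ a concatenation of $Dk_j$ blocks, where all blocks are chosen uniformly and independently. Starting from the empty word $W_0$, define
\[
u_j=W_{j-1}\,x_j\,y_j,\qquad\qquad W_j=u_j\,(3,1)\,\overline{y_j}\,(2B+2).
\]
Each $W_j$ extends $W_{j-1}$, so these words define a random irrational $\alpha$ whose partial quotients are at most $2B+2$.

We call \textbf{units} the blocks, the reversed blocks and the words $(3,1)$ and $(2B+2)$ of which this expansion is made. A unit has $K\leq4B$, so a word made of $i$ units has $K\leq(8B)^i$. The word $W_{j-1}$ consists of $o(k_j)$ units. In this section, the $o(\cdot)$ terms may depend on $B$ and $D$, but not on the random choices.

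Let $v_j=K(u_j\,(2))$, so that $v_j\leq(8B)^{(D+1+o(1))k_j}$. By Lemma~\ref{thm:Folding}, $[u_j\,(3,1)\,\overline{u_j}]=b_j/v_j^2$ for some integer $b_j$. This fraction and $\alpha$ both begin with $u_j\,(3,1)\,\overline{y_j}$. For $B$ large we have $(2D+1)\log B>\mu(D+1)\log8B$, and hence
\[
\Big|\alpha-\frac{b_j}{v_j^2}\Big|\leq B^{-2(2D+1)k_j}\leq v_j^{-2\mu},\qquad\text{for all large }j.
\]
Since $\alpha$ is of type $2$, to prove Proposition~\ref{thm:BoundedApproximation} it remains to show that almost surely
\begin{equation}\label{eq:SquareFree}
\log\sq(q_n)=o(\log q_n).
\end{equation}

\subsection{Square factors of the convergents}

Let $P_i$ be the word made of the first $i$ units. Every $q_n$ equals $K(P_ic)$ for some $i$ and some word $c$ in the finite set of prefixes of all possible units. Also $\log K(P_ic)\gtrsim i$. By the Borel--Cantelli lemma, \eqref{eq:SquareFree} follows if we prove that for every such $c$ and every $\epsilon>0$,
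\begin{equation}\label{eq:Summable}
\sum_i\mathbb P\Big(\sq\big(K(P_ic)\big)\geq e^{\epsilon i}\Big)<\infty.
\end{equation}

Fix $c$, $\epsilon$ and a large $i$. Let $j$ be the largest index such that $P_i$ contains all the units of $u_j\,(3,1)$, and put $k=k_j$. There are two cases, and which one occurs depends only on $i$:
\begin{itemize}
\item[\textbf{Case 1}] $P_i$ is $u_j\,(3,1)$ followed by $h\leq Dk$ reversed blocks. We set $t=0$.
\item[\textbf{Case 2}] $P_i$ is $W_j$ followed by $t\geq0$ new blocks. We set $h=Dk$.
\end{itemize}
In both cases, writing $H=\max(k,t)$, we have
\begin{equation}\label{eq:Units}
i=(D+1)k+h+t+o(k)\leq(2D+3)H.
\end{equation}
From now on we condition on $W_{j-1}$. Then $P_i$ depends on $(D+1)k+t$ independent blocks, and different choices of them give different words. We treat separately the square factors $s^2$ with $s\leq B^H$ and with $s>B^H$.

\subsubsection{Small square factors}
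Let $e^{\epsilon i}\leq s\leq B^H$. Let $n_0=o(i)$ be one plus the number of units of $W_{j-1}$, and let $b$ be the largest integer such that $(8B)^{b+n_0}<s$. For large $i$ we have $1\leq b\leq H$. We condition on all blocks except $b$ of them, chosen as follows.
\begin{itemize}
\item If $t\geq k$, we leave free the last $b$ blocks of $P_i$, and we let $z$ consist of these blocks followed by $c$. Then $P_ic=wz$ with $w$ fixed.
\item If $t<k$, we leave free the first $b$ blocks of $x_j$, and we let $z$ consist of $W_{j-1}$ followed by these blocks. The blocks of $x_j$ are never reflected, so $P_ic=zw$ with $w$ fixed.
\end{itemize}
In both situations $K(z)\leq(8B)^{b+n_0}<s$. By Lemma~\ref{thm:TwoWords}, \eqref{eq:Blocks} and the maximality of $b$,
\[
\mathbb P\big(s^2\mid K(P_ic)\big)\leq2\beta^{-b}\leq2\,(8B)^{-3b/2}\leq e^{o(i)}s^{-3/2}.
\]
Summing over $s$, we obtain
\begin{equation}\label{eq:Small}
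\mathbb P\Big(e^{\epsilon i}\leq\sq\big(K(P_ic)\big)\leq B^H\Big)\leq e^{-\epsilon i/2+o(i)}.
\end{equation}

\subsubsection{Large square factors}
We have $K(P_ic)\leq R:=(8B)^{i+1}$, and at most $\sum_{s>B^H}R/s^2\leq RB^{-H}$ integers $r\leq R$ satisfy $\sq(r)>B^H$. We claim that for large $i$,
\begin{equation}\label{eq:Anticoncentration}
\mathbb P\big(K(P_ic)=r\big)\leq2^{11i}B^{-i},\qquad\forall r\leq R.
\end{equation}

Fix $r$ and suppose that $K(P_ic)=r$. Write in lowest terms
\[
[P_ic]=\frac pr,\qquad[u_j\,(2)]=\frac av,\qquad[u_j\,(3,1)\,\overline{u_j}]=\frac{av+\kappa}{v^2},\quad\kappa=\pm1,
\]
and consider the integer
\[
\ell=r(av+\kappa)-pv^2.
\]
It has the following three properties.
\begin{itemize}
\item \textit{It is not too large.} The words $P_ic$ and $u_j\,(3,1)\,\overline{u_j}$ have a common prefix with $K\geq B^{(D+1)k+h}$. Since $v\leq(8B)^{(D+1)k+o(k)}$ and $(D+1)k\leq i$,
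\[
|\ell|\leq R\,v^2B^{-2(D+1)k-2h}\leq L,\qquad\text{where }\ L=e^{o(i)}\,2^{9i}B^{i-2h}.
\]
\item \textit{It is not zero.} In Case 1, $r\leq8B\,K(u_j\,(3,1)\,\overline{y_j})$, while $v^2\geq B^kK(u_j\,(3,1)\,\overline{y_j})$. Hence $r<v^2$, and the reduced fractions $p/r$ and $(av+\kappa)/v^2$ are different. In Case 2, after the common prefix $u_j\,(3,1)\,\overline{y_j}$, the complete quotient of $p/r$ is at least $2B+2$ and that of $(av+\kappa)/v^2$ is at most $2B+1$. So the fractions are again different.
\item \textit{It is not $\kappa r$.} We have
\begin{equation}\label{eq:Divisor}
\ell-\kappa r=v\,(ra-pv),
\end{equation}
and $p/r\neq a/v$ because $r\geq K(u_j\,(3,1))>K(u_j\,(2))=v$.
\end{itemize}

We now count the possible values of $p$. Choose the sign $\kappa$ and the divisor $g=\gcd(r,v)$ of $r$. Since $\ell$ is a nonzero multiple of $g$, there are at most $2L/g$ choices for $\ell$. By \eqref{eq:Divisor}, $v$ is a divisor of the nonzero integer $\ell-\kappa r$. Given $v$, the number $0\leq a<v$ solves $ra\equiv(\ell-\kappa r)/v\pmod v$, which has at most $g$ solutions. These data determine $p$. By the divisor bound, the integers $r$ and $\ell-\kappa r$ have $e^{o(i)}$ divisors, so $p$ takes at most $e^{o(i)}L$ values.

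Each value of $p$ corresponds to at most two words $P_ic$. Therefore, by \eqref{eq:Blocks} and \eqref{eq:Units},
\[
\mathbb P\big(K(P_ic)=r\big)\leq e^{o(i)}L\,\beta^{-(D+1)k-t}\leq e^{o(i)}\,2^{10i}B^{\,i-2((D+1)k+h+t)}=e^{o(i)}\,2^{10i}B^{-i},
\]
which proves \eqref{eq:Anticoncentration}. Summing over $r$ and using \eqref{eq:Units} once more, we get
\begin{equation}\label{eq:Large}
\mathbb P\Big(\sq\big(K(P_ic)\big)>B^H\Big)\leq RB^{-H}\,2^{11i}B^{-i}\leq8B\,\Big(2^{14}B^{-1/(2D+3)}\Big)^i.
\end{equation}
This is summable in $i$ if $B>2^{14(2D+3)}$, a condition that does not depend on $\epsilon$ or $c$. Estimates \eqref{eq:Small} and \eqref{eq:Large} give \eqref{eq:Summable}, which completes the proofs of Proposition~\ref{thm:BoundedApproximation} and Theorem~\ref{thm:Bounded}. \qed

\begin{thebibliography}{99}

\bibitem{ALL} C.~Aistleitner, G.~Larcher and M.~Lewko, Additive energy and the Hausdorff dimension of the exceptional set in metric pair correlation problems (with an appendix by J.~Bourgain). \emph{Israel J. Math.} 222 (2017), 463--485.

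\bibitem{BENV} V.~Banica, D.~Eceizabarrena, A.~R.~Nahmod and L.~Vega, Multifractality and intermittency in the limit evolution of polygonal vortex filaments. arXiv:2309.08114.

\bibitem{BV} V.~Beresnevich and S.~Velani, A mass transference principle and the Duffin--Schaeffer conjecture for Hausdorff measures. \emph{Ann. of Math.} 164 (2006), 971--992.

\bibitem{BT} M.~V.~Berry and M.~Tabor, Level clustering in the regular spectrum. \emph{Proc. Roy. Soc. London Ser. A} 356 (1977), 375--394.

\bibitem{BF} I.~Borosh and A.~S.~Fraenkel, A generalization of Jarn\'ik's theorem on Diophantine approximations. \emph{Indag. Math.} 34 (1972), 193--201.

\bibitem{Bu} Y.~Bugeaud, Sets of exact approximation order by rational numbers. \emph{Math. Ann.} 327 (2003), 171--190.

\bibitem{DS} R.~J.~Duffin and A.~C.~Schaeffer, Khintchine's problem in metric Diophantine approximation. \emph{Duke Math. J.} 8 (1941), 243--255.

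\bibitem{F} K.~Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 3rd ed. Wiley, 2014.

\bibitem{HB} D.~R.~Heath-Brown, Pair correlation for fractional parts of $\alpha n^2$. \emph{Math. Proc. Cambridge Philos. Soc.} 148 (2010), 385--407.

\bibitem{Kh} A.~Ya.~Khinchin, \emph{Continued Fractions}. University of Chicago Press, 1964.

\bibitem{MS} J.~Marklof and A.~Str\"ombergsson, Equidistribution of Kronecker sequences along closed horocycles. \emph{Geom. Funct. Anal.} 13 (2003), 1239--1280.

\bibitem{MF} M.~Mend\`es France, Sur les fractions continues limit\'ees. \emph{Acta Arith.} 23 (1973), 207--215.

\bibitem{PR} T.~Persson and H.~W.~J.~Reeve, A Frostman-type lemma for sets with large intersections, and an application to Diophantine approximation. \emph{Proc. Edinb. Math. Soc.} 58 (2015), 521--542.

\bibitem{RS} Z.~Rudnick and P.~Sarnak, The pair correlation function of fractional parts of polynomials. \emph{Comm. Math. Phys.} 194 (1998), 61--70.

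\bibitem{RSZ} Z.~Rudnick, P.~Sarnak and A.~Zaharescu, The distribution of spacings between the fractional parts of $n^2\alpha$. \emph{Invent. Math.} 145 (2001), 37--57.

\bibitem{Sh} J.~Shallit, Simple continued fractions for some irrational numbers. \emph{J. Number Theory} 11 (1979), 209--217.

\bibitem{TW} N.~Technau and A.~Walker, On the triple correlations of fractional parts of $n^2\alpha$. \emph{Canad. J. Math.} 74 (2022), 1347--1384.

\bibitem{Z} A.~Zaharescu, Correlation of fractional parts of $n^2\alpha$. \emph{Forum Math.} 15 (2003), 1--21.

\end{thebibliography}

\end{document}
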